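\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\title[The second main theorem for nondegenerate curves]{The second main theorem for differentially nondegenerate entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

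\begin{abstract}
An entire curve in a projective manifold is differentially nondegenerate if it satisfies no algebraic differential equation. We prove the second main theorem conjectured by Griffiths and Vojta for all such curves, with the counting function truncated at level one, for every projective manifold and every simple normal crossing divisor. More precisely, the curves which violate the inequality by a given margin all satisfy one and the same equation. We deduce that the entire curves in an orbifold of general type satisfy an algebraic differential equation, which extends a theorem of Demailly, and that a manifold containing a differentially nondegenerate curve is special.
\end{abstract}

\maketitle

\section{Introduction}

The central open problem in the value distribution theory of holomorphic curves is to extend Nevanlinna's second main theorem to targets of higher dimension. Let $X$ be a complex projective manifold of dimension $n$, $D$ a simple normal crossing divisor and $A$ an ample divisor on $X$. The conjecture of Griffiths \cite{Gr}, in the truncated form discussed by Vojta \cite{Vo}, predicts that a Zariski dense entire curve $f\colon\CC\to X$ satisfies, for every $\eps>0$,
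\begin{equation}\label{GV}
T_f(r,K_X+D)\le N^{(1)}_f(r,D)+\eps\,T_f(r,A)\quad\|.
\end{equation}
Here $N^{(1)}_f$ counts the points of $f^{-1}(D)$ without multiplicity, and the sign $\|$ means that a set of radii of finite measure is excluded.

For $n\ge2$ the known cases rely on a special geometry of the pair $(X,D)$. Cartan \cite{Car} treated hyperplanes in $\PP^n$, with truncation at level $n$. Truncation at level one was reached by Yamanoi \cite{Ya1} for abelian varieties, and by Noguchi, Winkelmann and Yamanoi \cite{NWY} for semi-abelian ones. The theorems of Ru and of Ru and Vojta \cite{Ru,RV} are valid on any variety, but they need divisors with many components and have no truncation. For a general hypersurface of large degree $d$ in $\PP^n$ there are inequalities truncated at level one \cite{HVX,BD}, with a coefficient smaller than the expected $d-n-1$. Sharp results are also available for equidimensional maps \cite{CG} and for families of curves \cite{Ya2,LZZ}.

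There is one result which needs no hypothesis of this kind. For $D=0$ and $K_X$ big, \eqref{GV} amounts to the Green--Griffiths conjecture that $X$ contains no Zariski dense entire curve. Green and Griffiths \cite{GG} for surfaces, and Demailly \cite{De} in every dimension, proved that the entire curves in such an $X$ satisfy an algebraic differential equation.

In this paper we prove the corresponding statement for the whole of \eqref{GV}. By a \emph{differential operator} on $X$ we mean a global Green--Griffiths jet differential with values in some line bundle. We call $f$ \emph{differentially nondegenerate} if, for every $k\ge0$, its $k$-jets are Zariski dense in the space of $k$-jets of $X$. For $f=(1:f_1:\dots:f_n)$ in $\PP^n$ this says that the $f_j$ and all their derivatives are algebraically independent over $\CC$.

\begin{theo}\label{main}
Let $X$ be a complex projective manifold, $D$ a simple normal crossing divisor, $A$ an ample divisor and $\eps>0$. There is a nonzero differential operator $P$ on $X$, depending only on these data, such that every entire curve $f\colon\CC\to X$ with $P(f)\not\equiv0$ has image not contained in $D$ and satisfies
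\[
T_f(r,K_X+D)\le N^{(1)}_f(r,D)+\eps\,T_f(r,A)+O(\log r)\quad\|.
\]
In particular, \eqref{GV} holds for every differentially nondegenerate entire curve and every $\eps>0$.
\end{theo}

For instance, such a curve in $\PP^n$ satisfies $(d-n-1-\eps)T_f(r,\cO(1))\le N^{(1)}_f(r,D)\ \|$ for \emph{every} smooth hypersurface $D$ of degree $d$. We stress that the theorem says nothing about the solutions of $P=0$, so it does not prove \eqref{GV} for all Zariski dense curves.

Our first application concerns orbifolds in the sense of Campana. Let $\Delta=\sum(1-1/m_i)D_i$, where $D=\sum D_i$ has simple normal crossings and $m_i\in\{2,3,\dots,\infty\}$. An \emph{orbifold entire curve} is an entire curve, not contained in $D$, which meets each $D_i$ only with multiplicities at least $m_i$. Campana, Darondeau and Rousseau \cite{CDR} discovered that Demailly's argument breaks down in this setting: there are orbifolds of general type with no nonzero orbifold jet differential. Differential equations were obtained in \cite{CDR,CDDR} under stronger positivity assumptions. We show that these assumptions are not needed.

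\begin{theo}\label{orb}
If $K_X+\Delta$ is big, then there is a nonzero differential operator on $X$ which vanishes on every orbifold entire curve of $(X,\Delta)$.
\end{theo}

Campana conjectured that a projective manifold with a Zariski dense entire curve is special, and proved that the manifolds dominated by $\CC^n$ are special \cite{Cam}. Our second application lies between these two statements.

\begin{theo}\label{special}
A projective manifold which contains a differentially nondegenerate entire curve is special.
\end{theo}

The idea of the proof is the following. A germ of curve with contact order $e$ along $\{x=0\}$ becomes transversal on the cyclic cover $w^e=x$. Each value of $e$ thus has its own natural jet coordinates, and its own condition for a jet differential to have a small pole. Usually one imposes a single condition which covers all the values of $e$, and much is lost in this way. We keep the conditions separate, and show that all of them together are negligible compared with the number of sections.

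Two ingredients come from earlier work. The appearance of the canonical class as a probabilistic average of the pieces of the jet bundle is due to Demailly \cite{De}. Our count of sections is a version of his argument, close to the algebraic one of Cadorel \cite{Cad}. The use of the law of large numbers to satisfy several filtrations at once is familiar from Diophantine approximation, see \cite{FW}.

Section 2 contains the standard material on logarithmic jet differentials. In Section 3 we put a probability measure on jet monomials and estimate the average number of sections. Section 4 describes the conditions attached to the contact orders and counts them. The two estimates are compared in Section 5, which gives Theorem \ref{main}. The applications are proved in Section 6.

\bigskip

\textbf{Notation and conventions.} Manifolds are connected and of positive dimension, and entire curves are non-constant. We use additive notation for line bundles, and put
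\[
\Omega:=\Omega^1_X(\log D),\qquad K:=\det\Omega=K_X+D .
\]
For $r\ge1$ and a line bundle $L$ with a smooth metric we set
\[
T_f(r,L):=\int_1^r\frac{d\rho}{\rho}\int_{|z|<\rho}f^*c_1(L),\qquad
N_f(r,E):=\int_1^r\frac{d\rho}{\rho}\sum_{|z|<\rho}\ord_zf^*E ,
\]
where $E$ is an effective divisor which does not contain $f(\CC)$. The function $N^{(1)}_f$ is obtained by replacing $\ord_z$ with $\min(1,\ord_z)$. The first main theorem gives $0\le N_f(r,E)\le T_f(r,E)+O(1)$. Either $f$ extends to $\PP^1$, or $T_f(r,A)/\log r\to\infty$. In the second case $f$ is called \emph{transcendental}. Differentially nondegenerate curves are transcendental. Our general reference is \cite{NW}.

\section{Preliminaries on jet differentials}

By a \emph{chart} we mean a polydisc $U\subset X$ with coordinates $x_1,\dots,x_n$ such that $D\cap U=\{x_1\cdots x_l=0\}$. For $k\ge1$ we put
\[
\eta_{j,k}:=d^k\log x_j\quad(j\le l),\qquad \eta_{j,k}:=d^kx_j\quad(j>l).
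\]

\begin{defin}
The sheaf of \emph{logarithmic jet differentials} is the graded algebra $\cJ=\bigoplus_{m\ge0}\cJ_m$ which on a chart is the polynomial algebra $\cO_U[\eta_{j,k}]$, the variable $\eta_{j,k}$ having weight $k$.
\end{defin}

Each $\cJ_m$ is a vector bundle, and $\cJ_1=\Omega$. A local section $P$ is evaluated on a germ of curve $\gamma(z)$, not contained in $D$, by reading $d$ as $d/dz$. The result $P(\gamma)$ is meromorphic, with poles only on $\gamma^{-1}(D)$. For $D=0$ we obtain the usual Green--Griffiths jet differentials of weight $m$ and arbitrary order.

Let $\cJ_+$ be the ideal of elements of positive weight. By the Leibniz rule the map $\omega\mapsto d^{k-1}\omega$ is $\cO_X$-linear modulo $\cJ_+^2$, and it identifies $\Omega$ with the part of weight $k$ of $\cJ_+/\cJ_+^2$. Therefore
\begin{equation}\label{graded}
\cJ_+^s/\cJ_+^{s+1}\cong\Sym^s\Big(\bigoplus_{k\ge1}\Omega\Big),
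\end{equation}
where the $k$-th summand has weight $k$.

The only analytic tool we need is the following.

\begin{lem}\label{jensen}
Let $L$ be a line bundle, $P\in H^0(X,\cJ_m\otimes L)$, and let $f$ be an entire curve, not contained in $D$, with $P(f)\not\equiv0$. Let $N_\infty(r)$ be the counting function of the poles of $P(f)$. Then
\[
T_f(r,-L)\le N_\infty(r)+O\big(\log^+T_f(r,A)+\log r\big)\quad\|.
\]
\end{lem}

\begin{proof}
Jensen's formula for the meromorphic section $P(f)$ of $f^*L$ gives
\[
T_f(r,-L)\le N_\infty(r)+\int_0^{2\pi}\log^+\|P(f)(re^{i\theta})\|\,\frac{d\theta}{2\pi}+O(1).
\]
By the lemma on the logarithmic derivative for jet differentials \cite[Chapter 4]{NW}, the integral is $O(\log^+T_f(r,A)+\log r)$ outside a set of finite measure.
\end{proof}

We also recall a rough bound for cohomology groups.

\begin{lem}\label{rough}
Let $B_1,\dots,B_p$ be line bundles on a smooth projective scheme $V$ of pure dimension $v$. There is a constant $C$ such that $h^i(V,\sum c_jB_j)\le C(1+\sum|c_j|)^v$ for all $i$ and all integers $c_j$.
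\end{lem}

\begin{proof}
The case $v=0$ is trivial. In general, writing each $B_j$ as a difference, we may assume that the $B_j$ are smooth very ample divisors. By the restriction sequence and induction on $v$, changing one coefficient by one changes $h^i$ by $O\big((1+\sum|c_j|)^{v-1}\big)$. After $\sum|c_j|$ such changes we reach the trivial bundle.
\end{proof}

\section{Random monomials}

We do not fix the weight $m$, but average over all weights. Let $\mathfrak M$ be the set of monomials $M=\prod\eta_{j,k}^{\ell_{j,k}}$, with $1\le j\le n$ and $k\ge1$. We put
\[
\wt(M):=\sum_{j,k}k\,\ell_{j,k},\qquad a_j(M):=\sum_k\ell_{j,k},\qquad s(M):=\sum_ja_j(M).
\]
For $0<t<1$ we give $M$ the probability $e^{-t\wt(M)}/Z$, where $Z=\prod_k(1-e^{-kt})^{-n}$. The exponents $\ell_{j,k}$ are then independent geometric random variables with mean $\mu_k=1/(e^{kt}-1)$. This is the usual model for random partitions, see \cite{Fr}. Each $a_j$ has mean
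\[
\mu:=\sum_{k\ge1}\frac1{e^{kt}-1}.
\]
Comparison with an integral, and the inequality $e^x-1\ge x^2/2$, give
\begin{equation}\label{mu}
\frac1t\log\frac1t\le\mu\le\frac{\pi^2}{3t^2}.
\end{equation}
Since $\mu$ is a continuous and strictly decreasing function of $t$, we can use $\mu$ as the parameter, and let it run through large integers. By \eqref{mu}, $t\to0$ and $t\mu\to\infty$ as $\mu\to\infty$.

\begin{defin}
For $\delta>0$, a monomial $M$ is \emph{$\delta$-exceptional} if $|a_j(M)-\mu|>\delta\mu$ for some $j$. We denote by $\mathbf 1_\delta$ the indicator function of the set of these monomials.
\end{defin}

The next lemma is a form of the classical fact that the number of parts of a random partition is concentrated around its mean \cite{EL}.

\begin{lem}\label{conc}
For fixed $\delta>0$ and $p\ge0$ we have $\EE\big[\mathbf 1_\delta\,(1+s/\mu)^p\big]\to0$ as $\mu\to\infty$.
\end{lem}

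\begin{proof}
Let $u=\pm t/2$ and $y_k=\mu_k(e^u-1)$. By convexity $e^{kt}-1\ge2k(e^{t/2}-1)$, hence $|y_k|\le1/(2k)$. We have $\EE[e^{u\ell_{j,k}}]=1/(1-y_k)$. Using $-\log(1-y)\le y+y^2$ for $|y|\le1/2$, and $e^u-1-u\le u^2$, we obtain
\[
\log\EE\big[e^{u(\ell_{j,k}-\mu_k)}\big]\le\mu_ku^2+\frac1{4k^2}.
\]
We sum over $k$. By independence and \eqref{mu},
\[
\log\EE\big[e^{u(a_j-\mu)}\big]\le\frac{\mu t^2}4+\frac{\pi^2}{24}<2 .
\]
Thus $\EE[e^{t|a_j-\mu|/2}]\le2e^2$, and so $\EE[|a_j/\mu-1|^q]=O\big((t\mu)^{-q}\big)\to0$ for each $q\ge1$. It follows that $\EE[\mathbf 1_\delta]\to0$, while $\EE[(1+s/\mu)^{2p}]$ remains bounded. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

From now on, until the end of the proof of Theorem \ref{operator}, we fix a number $\eps$ such that $1/\eps$ is a positive integer. For $\mu$ divisible by $1/\eps$ we put
\[
L_\mu:=\eps\mu A-\mu K .
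\]

\begin{prop}\label{lower}
There is $c>0$ such that, for all sufficiently large multiples $\mu$ of a fixed integer,
\[
\frac1Z\sum_{m\ge0}e^{-tm}\,h^0(X,\cJ_m\otimes L_\mu)\ge c\,\mu^n .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Reduction to line bundles.}
Resolving a rational section of the flag bundle of $\Omega$, we find a birational morphism $\pi\colon X'\to X$ from a projective manifold such that $\pi^*\Omega$ has a filtration by subbundles whose quotients are line bundles $B_1,\dots,B_n$. Then $\pi^*K=\sum B_j$. Choose a very ample $H$ on $X'$ such that $H-K_{X'}$ and all the $H\pm B_j$ are very ample. Since $\pi^*A$ is big, $b\,\pi^*A-H$ has a nonzero section for some integer $b\ge1$. We take $\mu$ such that $\lambda:=\eps\mu/b$ is an integer. Then
\[
h^0(X,\cJ_m\otimes L_\mu)\ge h^0\big(X',\pi^*\cJ_m\otimes(\lambda H-\mu\pi^*K)\big).
\]
By \eqref{graded}, the bundle on the right has a filtration whose quotients are the line bundles
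\[
\Lambda_M:=\lambda H+\sum_j\big(a_j(M)-\mu\big)B_j,\qquad \wt(M)=m .
\]
The function $h^0-h^1$ is superadditive in short exact sequences. Hence
\begin{equation}\label{sumM}
h^0(X,\cJ_m\otimes L_\mu)\ge\sum_{\wt(M)=m}\big(h^0(\Lambda_M)-h^1(\Lambda_M)\big).
\end{equation}

\textbf{Step 2.} \emph{The estimate.}
Put $\delta:=\eps/(2nb)$ and $c_j:=a_j(M)-\mu$. If $M$ is not $\delta$-exceptional, then $\lambda':=\lambda-\sum|c_j|$ is an integer with $\lambda'\ge\lambda/2>0$, and for suitable signs
\[
\Lambda_M=\lambda'H+\sum_j|c_j|\,(H\pm B_j).
\]
So $h^1(\Lambda_M)=0$ by Kodaira vanishing, and
\[
h^0(\Lambda_M)\ge h^0(\lambda'H)\ge\binom{\lambda'+n}{n}\ge\frac{(\lambda/2)^n}{n!}.
\]
For any $M$, Lemma \ref{rough} gives $h^1(\Lambda_M)\le C(\mu+s(M))^n$. We multiply \eqref{sumM} by $e^{-tm}/Z$ and sum over $m$. The result is at least
\[
\frac{(\eps\mu/2b)^n}{n!}\big(1-\EE[\mathbf 1_\delta]\big)-C\mu^n\,\EE\big[\mathbf 1_\delta(1+s/\mu)^n\big],
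\]
and we apply Lemma \ref{conc}.
\end{proof}

\section{Germs with a given contact order}

Let $Y$ be a component of $D$ and $e\ge1$ an integer. A germ $\gamma\colon(\CC,0)\to X$ is of \emph{type} $(Y,e)$ if $\ord_0\gamma^*Y=e$ and $\gamma(0)$ lies on no other component of $D$. We put
\[
\nu_e:=(1+\eps e)\mu .
\]

\begin{defin}
We denote by $\cF_m^{Y,e}\subset\cJ_m$ the subsheaf of the sections $P$ such that $P(\gamma)$ has a pole of order at most $\nu_e$ for every germ $\gamma$ of type $(Y,e)$ in the domain of $P$. We set $\cQ_m^{Y,e}:=\cJ_m/\cF_m^{Y,e}$.
\end{defin}

To describe this subsheaf, take a chart in which $Y=\{x_1=0\}$, and define
\[
\xi_1:=\frac1e\,d\log x_1,\qquad \xi_{k+1}:=d\xi_k+\xi_1\xi_k .
\]
On the cover $w^e=x_1$ we have $\xi_k=d^kw/w$. By induction, $\xi_k-\frac1e\eta_{1,k}$ is a polynomial with constant coefficients in $\eta_{1,1},\dots,\eta_{1,k-1}$, and it lies in $\cJ_+^2$. So we may use the $\xi_k$ as variables in place of the $\eta_{1,k}$, and every section of $\cJ_m$ has a unique expansion
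\begin{equation}\label{expansion}
P=\sum c_{\mathbf a,\mathbf b}(x)\,\xi^{\mathbf a}\eta^{\mathbf b},
\end{equation}
where $\eta^{\mathbf b}$ is a monomial in the $\eta_{j,k}$ with $j\ge2$. We write $|\mathbf a|$ and $|\mathbf b|$ for the numbers of factors in $\xi^{\mathbf a}$ and $\eta^{\mathbf b}$. The ideal $\cJ_+^s$ is spanned by the monomials with $|\mathbf a|+|\mathbf b|\ge s$.

\begin{lem}\label{local}
The section \eqref{expansion} lies in $\cF_m^{Y,e}$ if and only if $e\ord_Yc_{\mathbf a,\mathbf b}\ge|\mathbf a|-\nu_e$ for all $\mathbf a,\mathbf b$. In particular $\cF_m^{Y,e}$ is coherent, and it equals $\cJ_m$ when $\nu_e\ge m$.
\end{lem}

\begin{proof}
Assume $P\ne0$, and let $v$ be the minimum of $e\ord_Yc_{\mathbf a,\mathbf b}-|\mathbf a|$. On a germ of type $(Y,e)$ we have $x_1=w(z)^e$, where $w$ has a simple zero. Then $\xi_k(\gamma)=w^{(k)}/w$ has at most a simple pole, whatever $k$ is, and the $\eta_{j,k}(\gamma)$ with $j\ge2$ are holomorphic. Hence $w^{-v}P(\gamma)$ is holomorphic. Its value at $0$ is
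\[
\sum c^0_{\mathbf a,\mathbf b}(\gamma(0))\ \prod_kw^{(k)}(0)^{\mathbf a_k}\ \eta^{\mathbf b}(\gamma)(0).
\]
Here the sum runs over the terms which attain the minimum, and $c^0_{\mathbf a,\mathbf b}$ is the leading coefficient of $c_{\mathbf a,\mathbf b}$ along $Y$. For general $\gamma(0)\in Y$ this is a nonzero polynomial in the numbers $w^{(k)}(0)$ and $\eta_{j,k}(\gamma)(0)$, $k\le m$. These numbers can be prescribed freely, subject only to $w'(0)\ne0$. So $v$ is the least order of $P(\gamma)$ over the germs of type $(Y,e)$.
\end{proof}

The conditions were imposed at the smooth points of $D$, but they also control the poles at the crossings.

\begin{lem}\label{corner}
Let $\gamma$ be a germ not contained in $D$. Let $D_1,\dots,D_l$ be the components of $D$ through $\gamma(0)$, and $e_i:=\ord_0\gamma^*D_i$. If $P$ lies in $\cF_m^{D_i,e_i}$ near $\gamma(0)$ for all $i$, then $P(\gamma)$ has a pole of order at most $\sum_i\nu_{e_i}$.
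\end{lem}

\begin{proof}
Take a chart centred at $\gamma(0)$, with $D_i=\{x_i=0\}$. For each $i\le l$ replace the $\eta_{i,k}$ by the variables $\xi_{i,k}$ formed with the exponent $e_i$. These substitutions have constant coefficients and involve disjoint sets of variables, so the criterion of Lemma \ref{local} for one component is not affected by the substitutions for the others. Consider a term of the resulting expansion, with coefficient $c$ and with $a_i$ factors among the $\xi_{i,k}$. We have $e_i\ord_{D_i}c\ge a_i-\nu_{e_i}$ for each $i$. The order of this term on $\gamma$ is therefore at least $\sum_i(e_i\ord_{D_i}c-a_i)\ge-\sum_i\nu_{e_i}$.
\end{proof}

We now count the conditions.

\begin{prop}\label{upper}
There is a constant $C$, independent of $e$, $m$ and $\mu$, such that
\[
h^0(X,\cQ_m^{Y,e}\otimes L_\mu)\le C\sum_{\substack{\wt(M)=m\\ a_1(M)>\nu_e}}\big(\mu+s(M)\big)^n .
\]
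\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{A global filtration of $\cJ_m$.}
We filter $\cJ_m$ by the subsheaves $\cJ_m(-\alpha Y)$, $\alpha\ge0$. We refine the quotients $\cJ_m(-\alpha Y)|_Y$ by the powers of $\cJ_+$, as in \eqref{graded}. We refine once more by the filtration of the symmetric powers induced by the residue sequence
\[
0\longrightarrow\Omega'\longrightarrow\Omega|_Y\longrightarrow\cO_Y\longrightarrow0,\qquad \Omega':=\Omega^1_Y\big(\log(D-Y)|_Y\big).
\]
The graded pieces are the vector bundles on $Y$
\[
\cR^{\alpha,s,a}:=\cO_Y(-\alpha Y)\otimes\Big[\Sym^a\Big(\bigoplus_{k\ge1}\cO_Y\Big)\otimes\Sym^{s-a}\Big(\bigoplus_{k\ge1}\Omega'\Big)\Big]_m ,\qquad 0\le a\le s\le m,
\]
where $[\,\cdot\,]_m$ is the part of weight $m$. The rank of $\cR^{\alpha,s,a}$ is the number of $M\in\mathfrak M$ with $\wt(M)=m$, $s(M)=s$ and $a_1(M)=a$.

\textbf{Step 2.} \emph{The induced filtration of $\cQ_m^{Y,e}$.}
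In a chart, the class of $\xi_k$ in the $k$-th copy of $\Omega|_Y$ has nonzero residue, and the classes of the $\eta_{j,k}$, $j\ge2$, are a frame of $\Omega'$. So $\cR^{\alpha,s,a}$ has a frame given by the classes of the elements
\[
x_1^\alpha\,\xi^{\mathbf a}\eta^{\mathbf b}\quad\text{of weight } m,\qquad |\mathbf a|=a,\quad |\mathbf b|=s-a .
\]
A section \eqref{expansion} of the corresponding step of the filtration has, in this frame, the coordinates $(c_{\mathbf a,\mathbf b}/x_1^\alpha)|_Y$.

We apply Lemma \ref{local}. If $e\alpha\ge a-\nu_e$, the above elements lie in $\cF_m^{Y,e}$, so the corresponding graded piece of $\cQ_m^{Y,e}$ is zero. If $e\alpha<a-\nu_e$, the above coordinates vanish for every section of $\cF_m^{Y,e}$ in this step, so the graded piece of $\cQ_m^{Y,e}$ is the whole of $\cR^{\alpha,s,a}$. The induced filtration is finite, because $\cJ_m(-mY)\subset\cF_m^{Y,e}$. We conclude that
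\begin{equation}\label{sumR}
h^0(\cQ_m^{Y,e}\otimes L_\mu)\le\sum_{\nu_e<a\le s}\ \sum_{0\le\alpha<a}h^0(Y,\cR^{\alpha,s,a}\otimes L_\mu).
\end{equation}

\textbf{Step 3.} \emph{The sections of the graded pieces.}
Choose a very ample $H$ on $X$ such that $H+Y$, $H+K$, $H-A$ and $(\Omega')^\vee\otimes H$ are globally generated. Then there is an injective map of sheaves $\Omega'\to\cO_Y(H)^{\oplus(n-1)}$. For $\alpha<a$ it follows that $\cR^{\alpha,s,a}\otimes L_\mu$ injects into a direct sum of $\operatorname{rk}\cR^{\alpha,s,a}$ copies of $\cO_Y((s+2\mu)H)$. Since $\dim Y=n-1$, we get
\[
h^0(Y,\cR^{\alpha,s,a}\otimes L_\mu)\le C\,(\mu+s)^{n-1}\operatorname{rk}\cR^{\alpha,s,a}.
\]
In \eqref{sumR} the index $\alpha$ takes at most $s$ values, and the proposition follows.
\end{proof}

\begin{cor}\label{total}
As $\mu\to\infty$ we have
\[
\frac1Z\sum_{m\ge0}e^{-tm}\sum_{Y}\sum_{e\ge1}h^0(X,\cQ_m^{Y,e}\otimes L_\mu)=o(\mu^n).
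\]
\end{cor}

\begin{proof}
For a given $M$, the inequality $a_1(M)>(1+\eps e)\mu$ holds for at most $s(M)/(\eps\mu)$ values of $e\ge1$, and for none of them unless $M$ is $\eps$-exceptional. By Proposition \ref{upper}, each of the finitely many components $Y$ contributes at most
\[
C\eps^{-1}\mu^n\,\EE\big[\mathbf 1_\eps\,(1+s/\mu)^{n+1}\big].
\]
This is $o(\mu^n)$ by Lemma \ref{conc}.
\end{proof}

\section{The second main theorem}

The algebraic core of the paper is the following existence result.

\begin{theo}\label{operator}
Let $1/\eps$ be a positive integer. There exist a positive multiple $\mu$ of $1/\eps$, an integer $m\ge0$ and a nonzero section
\[
P\in H^0\big(X,\cJ_m\otimes\cO_X(\eps\mu A-\mu(K_X+D))\big)
\]
with the following property. If $\gamma$ is a germ not contained in $D$, and $\gamma(0)$ lies on exactly $l$ components of $D$, then $P(\gamma)$ has a pole of order at most $\mu\,(l+\eps\ord_0\gamma^*D)$.
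\end{theo}

\begin{proof}
By Proposition \ref{lower} and Corollary \ref{total}, for a suitable large $\mu$ there is an $m$ such that
\[
h^0(\cJ_m\otimes L_\mu)>\sum_Y\sum_{e\ge1}h^0(\cQ_m^{Y,e}\otimes L_\mu).
\]
So some nonzero section $P$ of $\cJ_m\otimes L_\mu$ lies in $\cF_m^{Y,e}\otimes L_\mu$ for all $Y$ and $e$. We apply Lemma \ref{corner}.
\end{proof}

Used directly, Theorem \ref{operator} counts a point of $f^{-1}(D)$ once for each component through its image. To count it only once, we first blow up.

\begin{lem}\label{blow}
For every $R>0$ there is a composition $\pi\colon X'\to X$ of blow-ups with smooth centres lying over $D$ such that:
\begin{enumerate}
\item $D':=\pi^{-1}(D)$ has simple normal crossings and $K_{X'}+D'=\pi^*(K_X+D)$;
\item writing $\pi^*D=\sum c_iD_i'$, we have $c_i+c_j\ge R$ whenever $i\ne j$ and $D_i'\cap D_j'\ne\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
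Start from $X'=X$. Among the pairs of components which meet, choose one for which $c:=c_i+c_j$ is minimal, and blow up $D_i'\cap D_j'$. This preserves (1) and separates the two components. The exceptional components have coefficient $c$, so every new pair has sum greater than $c$. Hence the number of intersecting pairs with sum $c$ decreases. After finitely many steps the minimum has increased, and we repeat until (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \emph{The choice of the operator.}
Choose an integer $c\ge1$ such that $cA-D$ is ample, and apply Lemma \ref{blow} with $R\ge3nc/\eps$. On $X'$ there is an ample divisor of the form $A'=k\pi^*A-E$, with $E$ effective and supported on $D'$. Choose $\eps'$, the inverse of a positive integer, with $(k+c)\eps'\le\eps/3$. Let $P'$ and $\mu$ be given by Theorem \ref{operator} for $(X',D',A',\eps')$.

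Over $X\setminus D$ the section $P'$ is an algebraic jet differential with values in the line bundle $\eps'\mu kA-\mu K$. Multiplying it by a high power of the equation of $D$, we obtain a nonzero differential operator $P$ on $X$ which vanishes along $D$.

\textbf{Step 2.} \emph{The inequality.}
Let $P(f)\not\equiv0$. Then $f(\CC)\not\subset D$, so $f$ lifts to a curve $g\colon\CC\to X'$, and $P'(g)\not\equiv0$. Write $T(r):=T_f(r,A)$. The first main theorem gives
\[
T_g(r,A')\le kT(r)+O(1),\qquad N_g(r,D')\le N_f(r,D)\le cT(r)+O(1).
\]
A point of $X'$ lies on at most $n$ components of $D'$. If $g(z)$ lies on two or more of them, then $\ord_zf^*D\ge R$. Therefore
\[
\sum_iN^{(1)}_g(r,D_i')\le N^{(1)}_f(r,D)+\frac nR\,N_f(r,D).
\]
We apply Lemma \ref{jensen} to $P'$ and divide by $\mu$. With $S(r)=O(\log^+T(r)+\log r)$, we obtain outside a set of finite measure
\begin{align*}
T_f(r,K_X+D)&\le\sum_iN^{(1)}_g(r,D_i')+\eps'N_g(r,D')+\eps'T_g(r,A')+S(r)\\
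&\le N^{(1)}_f(r,D)+\frac{2\eps}3\,T(r)+S(r).
\end{align*}
Since $S(r)\le\frac\eps3T(r)+O(\log r)$, this is the required inequality.

Finally, if $f$ is differentially nondegenerate, then $P(f)\not\equiv0$ for every nonzero $P$, and $\log r=o(T(r))$. As $\eps$ is arbitrary, \eqref{GV} follows.
\end{proof}

\begin{rem}\label{sharp}
By interpolation at the positive integers one finds an entire curve in $\CC^n$ whose $k$-jets are dense for every $k$. Its image under any holomorphic map $\CC^n\to X$ of generic rank $n$ is differentially nondegenerate. In particular there are such curves in $(\CC^*)^n\subset\PP^n$. If $D$ has degree $d>n+1$ and contains the coordinate hyperplanes, they satisfy $N^{(1)}_f(r,D)\le(d-n-1)T_f(r,\cO(1))+O(1)$. So the class $K_X+D$ in Theorem \ref{main} cannot be replaced by a larger multiple.
\end{rem}

\section{Orbifolds and special varieties}

We begin with the orbifold version of Demailly's theorem.

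\begin{proof}[Proof of Theorem \ref{orb}]
Write $k(K_X+\Delta)\sim A+E$, with $k$ a positive integer, $A$ ample and $E$ effective, and let $\sigma$ be the equation of $E$. Let $P$ be given by Theorem \ref{main} for $\eps=1/(2k)$, and let $m$ be its weight. We claim that $\sigma P$ vanishes on every orbifold entire curve $f$.

Suppose first that $f$ is transcendental and $(\sigma P)(f)\not\equiv0$. We have
\[
N^{(1)}_f(r,D)\le\sum_i\frac1{m_i}N_f(r,D_i)\le T_f(r,D-\Delta)+O(1).
\]
As $f(\CC)\not\subset E$, Theorem \ref{main} yields
\[
\frac1k\,T_f(r,A)\le T_f(r,K_X+\Delta)+O(1)\le\frac1{2k}\,T_f(r,A)+O(\log r)\quad\|,
\]
which is impossible for a transcendental curve.

If $f$ is rational, fix $z_0\in\CC$ and put $\varphi(z):=z_0+z+z^{m+1}e^z$. Then $f\circ\varphi$ is a transcendental orbifold curve, and its $m$-jet at $0$ is the $m$-jet of $f$ at $z_0$. By the first case $(\sigma P)(f)$ vanishes at $z_0$.
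\end{proof}

\begin{rem}
There is no conflict with the vanishing theorems of \cite{CDR}. The orbifold jet differentials considered there are locally spanned by monomials in the usual jet coordinates, whereas our operators exploit cancellations between monomials. For example, take the multiplicity $2$ along $\{x=0\}$, and
\[
Q:=x^2\Big(\frac{d^2x}{x}-\frac12\Big(\frac{dx}{x}\Big)^2\Big)^3 .
\]
The expression in brackets has a pole of order at most $1$ on germs with contact order $2$, and at most $2$ on all germs. So $Q$ is holomorphic on every germ with contact order at least $2$. Its monomial $(d^2x)^3/x$, however, has a pole on the germ $x=z^2$.
\end{rem}

We turn to special varieties. We use the following characterization, proved in \cite{Cam}, as a definition.

\begin{defin}
A projective manifold $X$ is \emph{special} if there is no line bundle $L$ with a nonzero map $L\to\Omega^p_X$, $p\ge1$, and with Iitaka dimension $\kappa(L)=p$.
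\end{defin}

We need two known results. The first is Bogomolov's theorem \cite{Bo}: if such an $L$ exists and $\psi\colon X\dashrightarrow B$ is its Iitaka fibration, then $L$ and $\psi^*K_B$ span the same line in $\Omega^p_X$ at the general point. The second is the toroidalization theorem of Abramovich and Karu \cite[Theorem 2.1]{AK}. It says that a fibration between projective varieties becomes, after birational modifications of source and target, a toroidal morphism $\psi\colon(X',D')\to(B,G)$ between projective manifolds with simple normal crossing divisors. In particular $\psi^{-1}(G)\subset D'$, and $\psi^*\Omega^1_B(\log G)$ is a subbundle of $\Omega^1_{X'}(\log D')$.

\begin{proof}[Proof of Theorem \ref{special}]
Suppose that $X$ is not special, and let $L\to\Omega^p_X$ be as above. We resolve the map given by a sufficiently divisible multiple of $L$, and pass to a toroidal model $\psi\colon(X',D')\to(B,G)$, where $\dim B=p$. Let $L'$ be the pull-back of $L$ to $X'$, and let $A_B$ be ample on $B$. A multiple of $L'$ is the sum of an effective divisor and the pull-back of a big divisor on $B$. Hence $kL'-\psi^*A_B$ has a nonzero section for some $k\ge1$.

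Let $E$ be the reduced divisor $\psi^{-1}(G)$. We claim that
\begin{equation}\label{bog}
\psi^*(K_B+G)-E-L'\quad\text{has a nonzero section.}
\end{equation}
Since $\psi^*(K_B+G)$ is a subbundle of $\Omega^p_{X'}(\log D')$, Bogomolov's theorem shows that the map $L'\to\Omega^p_{X'}(\log D')$ factors through it. At a general point of a component $E_0$ of $E$, pull back a local frame of $\Omega^1_B(\log G)$. We get $p$ logarithmic forms which are linearly independent along $E_0$, and at least one of them has nonzero residue. So their wedge product, which generates $\psi^*(K_B+G)$, has a pole along $E_0$. The sections of $L'$ are holomorphic forms, hence the map $L'\to\psi^*(K_B+G)$ vanishes along $E_0$. This proves \eqref{bog}.

Assume now that $X$ contains a differentially nondegenerate curve. Let $g$ be its lift to $X'$, and $h:=\psi\circ g$. A dominant map induces dominant maps on jet spaces, so $h$ is differentially nondegenerate. Since $h^{-1}(G)=g^{-1}(E)$ as sets, we have
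\[
N^{(1)}_h(r,G)\le N_g(r,E)\le T_g(r,E)+O(1).
\]
The curve $g$ is Zariski dense. Thus \eqref{bog} and Theorem \ref{main} for $(B,G)$ give
\[
\frac1k\,T_h(r,A_B)\le T_g(r,L')+O(1)\le T_h(r,K_B+G)-T_g(r,E)+O(1)\le\eps\,T_h(r,A_B)+O(1)\quad\|.
\]
For $\eps<1/k$ this is a contradiction.
\end{proof}

\end{document}
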